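\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Si}{\Sigma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[Embedded toric degenerations of flag varieties]{Embedded toric degenerations of flag varieties in all Lie types}
\author{Claude}
\date{Autonomous unpublished manuscript}

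\begin{abstract}
We show that every flag variety $G/P$, embedded by any ample line bundle, degenerates inside its projective space to a projectively normal toric variety whose ideal has a quadratic Gr\"obner basis. The polytopes of these toric varieties are the Nakashima--Zelevinsky polytopes attached to an arbitrary Coxeter element. We prove that they are lattice polytopes and that their sets of lattice points are additive in the highest weight. Consequently, the dual canonical bases of the fundamental representations form a Khovanskii basis of the Cox ring. This proves the conjecture of Spacek and Wang that every embedded homogeneous space has a Chevalley polytope that is a Newton--Okounkov body. The proof is the same in all types. To our knowledge, such degenerations were known in types $F_4$, $E_6$, $E_7$ and $E_8$ at most for special weights.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
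\tableofcontents

\section{Introduction}
Let $X=G/P\subset\PP(V_\la)$ be the orbit of the highest weight line in an irreducible representation of a complex semisimple group $G$. In \cite{GL}, Gonciulea and Lakshmibai degenerate $X$ to a toric variety when $G$ has type $A$ or $P$ is minuscule. Their degenerations take place inside the given projective space, and the limit is projectively normal and cut out by quadratic binomials. Caldero \cite{Cal} and Alexeev and Brion \cite{AB} later obtained toric degenerations in all types from string polytopes. These polytopes need not have integral vertices, even for the standard reduced words in types $B$ and $D$ \cite{Ste2}, so in general one has to change the embedding first.

It has remained an open problem whether the original embedding can always be kept. Degenerations with this property come from PBW bases in the classical types and in type $G_2$ \cite{FFL,Gor1,Gor2}, and for multiples of a few exceptional fundamental weights \cite{BD}. Fujita \cite{Fuj} proved that Nakashima--Zelevinsky polytopes are integral and additive in $\la$ under a hypothesis on their fibres, which he verified for particular words in the classical types and in type $G_2$. Spacek and Wang \cite{SW} attach to each reduced expression for $G/P$ a valuation and a \emph{Chevalley polytope}, the convex hull of the values of the linear forms. They conjecture that for a suitable reduced expression this polytope is the whole Newton--Okounkov body, and they prove this for minuscule spaces.

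We solve the problem in all types. Number the simple roots $1,\ldots,n$ in any way. The periodic sequence $1,\ldots,n,1,\ldots,n,\ldots$ gives an embedding of the crystal of $V_\la$ into a lattice, and we denote its image by $\Si_\la$. We prove that
\begin{equation}\label{eq:intro}
\Si_\la+\Si_\mu=\Si_{\la+\mu}
\end{equation}
for all dominant weights $\la$ and $\mu$, and that $\Si_\la$ is the set of all lattice points of its convex hull. It follows that $X$ degenerates inside $\PP(V_\la)$ to a projectively normal toric variety; see Theorem~\ref{thm:main}. We then show that the ideal of this toric variety has a quadratic Gr\"obner basis, whose standard monomials are described by the vanishing of one explicit bilinear expression; see Theorem~\ref{thm:groebner}. Both results also hold for the Cox ring of $G/P$.

\begin{ex}
Let $V_\la$ be the seven-dimensional representation of $G_2$, so that $X$ is a smooth quadric in $\PP^6$. If the short simple root comes first, then $\Si_\la$ consists of the vectors
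\[
00000,\quad 10000,\quad 11000,\quad 11100,\quad 11200,\quad 11210,\quad 11211,
\]
and the limit is the toric quadric $X_{11100}^2=X_{11000}X_{11200}$. The same construction degenerates the $106$-dimensional variety $E_8/P_4$ in its minimal embedding.
\end{ex}

The proof identifies $\Si_\la$ with the set of dimension vectors of certain framed modules. Identity \eqref{eq:intro} then comes from cutting a module into a submodule and a quotient. In simply-laced types these modules are the points of Nakajima's graded quiver varieties, whose relation to monomial crystals is due to him \cite{Nkj}. In those types, \eqref{eq:intro} translates into the connectedness of a product of monomial crystals, which follows from the work of Kamnitzer, Tingley, Webster, Weekes and Yacobi \cite{KTWWY}; see also \cite{Gib}. We are not aware that the consequences for toric degenerations have been drawn before. To treat all types together we work over a species, following Dlab and Ringel \cite{DR}; species were used to realize crystals by Nandakumar and Tingley \cite{NT}. Our arguments about modules use only linear algebra and do not rely on the results of these five papers.

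The article is organized as follows. Section~\ref{sec:notation} fixes notation, and section~\ref{sec:crystal} recalls how $\Si_\la$ arises as the value set of a valuation. Framed modules are introduced in section~\ref{sec:modules}. We state the degeneration theorem in section~\ref{sec:statement} and derive it in section~\ref{sec:proof} from four lemmas, which are proved in section~\ref{sec:lemmas}. Section~\ref{sec:groebner} contains the Gr\"obner basis, and section~\ref{sec:examples} gives examples.

\section{Conventions and notation}\label{sec:notation}
Let $G$ be a simply-connected semisimple complex group of rank $n$, with simple roots $\al_1,\ldots,\al_n$ in an arbitrary fixed order and fundamental weights $\om_1,\ldots,\om_n$. Put $a_{ij}=\langle\al_j,\al_i^\vee\rangle$, and choose positive integers $d_i$ with $d_ia_{ij}=d_ja_{ji}$. The lowering Chevalley generators $f_i$ give one-parameter subgroups $y_i(t)=\exp(tf_i)$, which generate a maximal unipotent subgroup $U_-$. We write $s_i$ for the simple reflections and $w_0$ for the longest element of the Weyl group. For a standard parabolic subgroup $P$, we write $w^P$ for the minimal coset representative of $w_0$.

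For a dominant weight $\la$, let $V_\la$ be the irreducible representation with highest weight vector $v_\la$, and let $P_\la$ be the stabilizer of $\C v_\la$. We regard $V_\la^*$ as a subspace of $\C[U_-]$ by sending $p$ to the function $u\mapsto p(uv_\la)$. The products of elements of $V_\la^*$ and $V_\mu^*$ then span $V_{\la+\mu}^*$. The homogeneous coordinate ring of $G/P_\la\subset\PP(V_\la)$ is $\bigoplus_{m\ge0}V_{m\la}^*$.

For an integer $k$, let $i_k\in\{1,\ldots,n\}$ be congruent to $k$ modulo $n$. We abbreviate $\al_{i_k}$, $f_{i_k}$, $y_{i_k}$, $s_{i_k}$, $d_{i_k}$ and $a_{i_ki_l}$ to $\al_k$, $f_k$, $y_k$, $s_k$, $d_k$ and $a_{kl}$. The coordinates of a weight are \emph{not} extended periodically: we put $\la_k=\langle\la,\al_k^\vee\rangle$ for $1\le k\le n$, and $\la_k=0$ for $k>n$.

Let $\Z^\infty$ be the group of integer sequences $x=(x_1,x_2,\ldots)$ with finite support, with standard basis $e_1,e_2,\ldots$. We put $x_k=0$ for $k\le0$ and $|x|=\sum_kx_k$. Inequalities between sequences are meant coordinatewise. For $k\ge1$ define
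\begin{equation}\label{eq:gamma}
\ga_k(\la,x)=\la_k+\sum_{k-n<l<k}|a_{kl}|\,x_l-x_k-x_{k-n}.
\end{equation}
This is a linear function of the pair $(\la,x)$. Adding $e_k$ to $x$ lowers both $\ga_k$ and $\ga_{k+n}$ by one.

\section{The Kashiwara embedding and its valuation}\label{sec:crystal}
The material in this section is known. Fix a dominant weight $\la$ and an index $i\in\{1,\ldots,n\}$. For $x\in\Z^\infty$, consider the sequence
\begin{equation}\label{eq:sequence}
\sigma_{i-n},\ \sigma_i,\ \sigma_{i+n},\ \sigma_{i+2n},\ \ldots
\end{equation}
defined by
\[
\sigma_{i-n}=-\la_i+\sum_{l\ge1}a_{il}x_l
\qquad\text{and}\qquad
\sigma_k=x_k+\sum_{l>k}a_{kl}x_l\quad(k\ge1).
\]
This sequence is eventually zero, and
\begin{equation}\label{eq:difference}
\sigma_k-\sigma_{k-n}=\ga_k(\la,x)\qquad(k\ge1).
\end{equation}
Let $k$ be the first index at which \eqref{eq:sequence} attains its maximum. Put $\tilde f_ix=x+e_k$ if $k\ge1$, and leave $\tilde f_ix$ undefined if $k=i-n$.

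Let $B(\infty)$ be Kashiwara's crystal, with highest element $b_\infty$, starred raising operators $\tilde e_i^*$ and starred string lengths $\varepsilon_i^*$. The crystal of $V_\la$ is identified with $B(\la)=\{b\in B(\infty)\mid\varepsilon_i^*(b)\le\la_i\text{ for all }i\}$. For $b\in B(\infty)$, define $\Psi(b)=(x_1,x_2,\ldots)$ by
\[
b_0=b,\qquad x_k=\varepsilon_{i_k}^*(b_{k-1}),\qquad b_k=(\tilde e_{i_k}^*)^{x_k}b_{k-1}.
\]
We have $b_k=b_\infty$ for large $k$, and $\Psi:B(\infty)\to\Z^\infty$ is injective. We use the following facts.

\begin{thm}[Kashiwara \cite{Kas1,Kas2,Kas3}, Nakashima--Zelevinsky \cite{NZ}, Nakashima \cite{Nks}]\label{thm:known}
The dual canonical basis $\{p_b\mid b\in B(\infty)\}$ of $\C[U_-]$ consists of weight vectors, has $p_{b_\infty}=1$, and satisfies \textbf{(i)} and \textbf{(ii)} below. The map $\Psi$ satisfies \textbf{(iii)}.
\begin{itemize}
\item[\textbf{(i)}] The $p_b$ with $b\in B(\la)$ form a basis of $V_\la^*$.
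\item[\textbf{(ii)}] If $m=\varepsilon_i^*(b)$ and $b'=(\tilde e_i^*)^mb$, then $p_b(uy_i(t))$ equals $t^mp_{b'}(u)$ plus terms of lower degree in $t$.
\item[\textbf{(iii)}] The map $\Psi$ carries the lowering operators of the crystal $B(\la)$ to the partially defined operators $\tilde f_i$ above.
\end{itemize}
\end{thm}

\begin{df}
Put $\Si_\la=\Psi(B(\la))$ and $\Delta_\la=\conv(\Si_\la)$. For $x=\Psi(b)$ we write $p_x=p_b$.
\end{df}

Thus $\#\Si_\la=\dim V_\la$, and $\Si_\la$ consists of the vectors that can be reached from $0$ by the operators $\tilde f_i$. We say that $x'$ is \emph{lexicographically smaller} than $x$ if $x'_k<x_k$ at the first index $k$ where they differ.

\begin{lem}\label{lem:leading}
Let $x\in\Si_\la$ be supported in $\{1,\ldots,N\}$. Then $p_x(y_N(t_N)\cdots y_1(t_1))$ is homogeneous of degree $|x|$, and equals $t^x$ plus a combination of lexicographically smaller monomials.
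\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:known}\,\textbf{(ii)} to $t_1,\ldots,t_N$ in turn. Homogeneity holds because $p_x$ is a weight vector.
\end{proof}

Only $\dim G/P_\la$ of the coordinates are needed. Define $c=c(\la)\in\Z^\infty$ by
\begin{equation}\label{eq:greedy}
\xi_0=\la,\qquad c_k=\max\bigl(0,\langle\xi_{k-1},\al_k^\vee\rangle\bigr),\qquad \xi_k=\xi_{k-1}-c_k\al_k.
\end{equation}

\begin{lem}\label{lem:support}
Let $P=P_\la$. The support $\{k_1<\cdots<k_\ell\}$ of $c$ depends only on $P$, and
\begin{equation}\label{eq:word}
w^P=s_{k_\ell}\cdots s_{k_1}
\end{equation}
is a reduced expression. Every $x\in\Si_\la$ satisfies $0\le x\le c$.
\end{lem}
\begin{proof}
For a minimal coset representative $w$, we have $\langle w\la,\al_i^\vee\rangle>0$ exactly when $s_iw$ is a minimal coset representative that is longer than $w$. This condition depends only on $P$. The recursion \eqref{eq:greedy} applies $s_k$ precisely in this case, and it becomes stationary precisely at $w_0\la$. This proves the first assertion.

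Let $x^-\in\Si_\la$ be the element of lowest weight, and let $N$ be large. Up to a scalar, $p_{x^-}(u)$ is the coefficient of the lowest weight vector in $uv_\la$. So a monomial $t^m$ occurs in $p_{x^-}(y_N(t_N)\cdots y_1(t_1))$ exactly when $f_N^{m_N}\cdots f_1^{m_1}v_\la$ is a nonzero vector of weight $w_0\la$. This holds for $m=c$. No lexicographically larger $m$ occurs, since $f_k^{c_k+1}$ kills the extremal vector of weight $\xi_{k-1}$. Hence $x^-=c$ by Lemma~\ref{lem:leading}. Every $x\in\Si_\la$ can be lowered to $x^-$, and each lowering step adds a unit vector.
\end{proof}

\begin{df}\label{df:valuation}
Let $P=P_\la$ and $0\ne p\in V_\la^*$. Among the monomials of least total degree in
\[
p\bigl(y_{k_\ell}(t_{k_\ell})\cdots y_{k_1}(t_{k_1})\bigr),
\]
let $t^{\nu(p)}$ be the lexicographically largest.
\end{df}

This is the minimal term for a degree reverse lexicographic order, so $\nu$ is the valuation that \cite{SW} attaches to the expression \eqref{eq:word}. Lemmas~\ref{lem:leading} and \ref{lem:support} give $\nu(p_x)=x$. As these values are distinct, we recover the result of Fujita and Naito \cite{FN} that
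\begin{equation}\label{eq:values}
\nu(V_\la^*\setminus\{0\})=\Si_\la.
\end{equation}
In particular, $\Delta_\la$ is the Chevalley polytope of \eqref{eq:word}. By \cite{FO}, one obtains the same value set by minimizing first the exponent of $t_{k_\ell}$, then that of $t_{k_{\ell-1}}$, and so on; we will not need this.

\section{Framed modules over a species}\label{sec:modules}
Fix a finite field $\F$, and let $\F_i$ be its extension of degree $d_i$ in a fixed algebraic closure. For $i\neq j$, the number $d_i|a_{ij}|=d_j|a_{ji}|$ is divisible by the degree of the compositum $\F_i\F_j$. We can therefore choose an $\F_i\F_j$-vector space $M_{ij}=M_{ji}$ of this dimension over $\F$. Then $\dim_{\F_i}M_{ij}=|a_{ij}|$.

The $\F_i\F_j$-vector spaces $M_{ji}$ and $\Hom_{\F_i}(M_{ij},\F_i)$ have the same dimension. Fix an isomorphism between them for each ordered pair $(i,j)$. For a finite-dimensional $\F_i$-space $A$ and a finite-dimensional $\F_j$-space $B$, the tensor-hom adjunction gives an $\F$-linear bijection
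\begin{equation}\label{eq:adjunction}
\Hom_{\F_j}(B,M_{ji}\otimes_{\F_i}A)\longrightarrow\Hom_{\F_i}(M_{ij}\otimes_{\F_j}B,A),\qquad\varphi\longmapsto\widehat\varphi,
\end{equation}
which is natural in $A$ and $B$. In simply-laced types one can take all $\F_i=\F$ and $M_{ij}=\F$ or $0$, so that $\widehat\varphi=\varphi$. We extend the notation $\F_k$, $M_{kl}$ periodically.

\begin{df}\label{df:module}
Consider the following data:
\begin{itemize}
\item for each $k\ge1$, an $\F_k$-space $W_k$ of dimension $\la_k$;
\item for each $k\ge1$, a finite-dimensional $\F_k$-space $A_k$, almost all of them zero (we put $A_k=0$ for $k\le0$);
\item for each $k\ge1$, an $\F_k$-linear map
\[
\varphi_k:A_k\longrightarrow E_k(A):=W_k\oplus\bigoplus_{k-n<l<k}M_{kl}\otimes_{\F_l}A_l.
\]
\end{itemize}
Denote the component of $\varphi_k$ in $M_{kl}\otimes A_l$ by $\varphi_{kl}$. For $k>n$, let $\psi_k:E_k(A)\to A_{k-n}$ be the map with components $\widehat\varphi_{l,k-n}$. For $k\le n$, put $\psi_k=0$.

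These data form a \emph{$\la$-framed module} $A$ if every $\varphi_k$ is injective and $\psi_k\varphi_k=0$ for all $k$. Its \emph{dimension vector} is $(\dim_{\F_k}A_k)_{k\ge1}$. We write $D_\la\subset\Z^\infty$ for the set of dimension vectors of $\la$-framed modules.
\end{df}

Each $\varphi_{lk}$ with $k\ge1$ is used twice: as a component of $\varphi_l$, and through its adjoint as a component of $\psi_{k+n}$. If $A$ has dimension vector $x$, then
\begin{equation}\label{eq:euler}
\ga_k(\la,x)=\dim E_k(A)-\dim A_k-\dim A_{k-n},
\end{equation}
where dimensions are taken over $\F_k$.

\begin{rem}\label{rem:sub}
Let $W_k'\subset W_k$ and $A_k'\subset A_k$ be subspaces, and let $E_k(A')\subset E_k(A)$ be formed from them. Suppose that $\varphi_k(A'_k)\subset E_k(A')$ for all $k$. Then the $\varphi_k$ induce maps on the subspaces and on the quotients. By the naturality of \eqref{eq:adjunction}, the associated maps $\psi_k$ are the ones induced by those of $A$. So the relations $\psi_k\varphi_k=0$ pass to both $A'$ and $A/A'$. Injectivity of $\varphi_k$ passes to $A'$.
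\end{rem}

\begin{lem}\label{lem:cut}
Let $A$ be a $(\la+\mu)$-framed module, and let $W'_k\subset W_k$ be subspaces of dimensions $\mu_k$. Define recursively
\[
A'_k=\varphi_k^{-1}\bigl(E_k(A')\bigr).
\]
Then $A'$ is a $\mu$-framed module and $A/A'$ is a $\la$-framed module.
\end{lem}
\begin{proof}
The recursion makes sense because $E_k(A')$ involves only $W'_k$ and the $A'_l$ with $l<k$. By construction, $A_k/A_k'\to E_k(A)/E_k(A')$ is injective. The rest is Remark~\ref{rem:sub}.
\end{proof}

\section{Statement of the degeneration theorem}\label{sec:statement}
Fix dominant weights $\la^1,\ldots,\la^r$. For $m\in\N^r$, where $0\in\N$, put $\la(m)=\sum_jm_j\la^j$. Consider the graded ring and the set
\[
R=\bigoplus_{m\in\N^r}V_{\la(m)}^*,\qquad\Si=\{(m,x)\mid m\in\N^r,\ x\in\Si_{\la(m)}\}.
\]
For $r=1$, the ring $R$ is the homogeneous coordinate ring of an embedded flag variety. If the $\la^j$ are the fundamental weights that extend to characters of $P$, it is the Cox ring of $G/P$. In all cases $R$ is a quotient of the $\N^r$-graded polynomial ring
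\[
S=\C[X_{j,x}\mid1\le j\le r,\ x\in\Si_{\la^j}],
\]
where $X_{j,x}$ maps to $p_x\in V_{\la^j}^*$.

\begin{thm}\label{thm:main}
Let $G$ be any simply-connected semisimple complex group, with any numbering of its simple roots.
\begin{itemize}
\item[\textbf{(i)}] For all dominant weights $\la$ and $\mu$, we have $\Si_\la+\Si_\mu=\Si_{\la+\mu}$.
\item[\textbf{(ii)}] The lattice points of $\Delta_\la$ are exactly the elements of $\Si_\la$. The lattice polytope $\Delta_\la$ has the integer decomposition property, equals the Minkowski sum $\sum_{i=1}^n\la_i\Delta_{\om_i}$, and is the Newton--Okounkov body of $G/P_\la\subset\PP(V_\la)$ for $\nu$.
\item[\textbf{(iii)}] The set $\Si$ is a normal affine semigroup. There is an $\N^r$-graded quotient $\cR$ of $S[\tau]$, flat over $\C[\tau]$, whose fibres over $\tau\ne0$ are isomorphic to $R$ and whose fibre over $\tau=0$ is $\C[\Si]$. The fibre over $\tau=1$ is the given quotient $S\to R$.
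\end{itemize}
\end{thm}

For $r=1$, part \textbf{(iii)} gives a flat family in $\PP(V_\la)\times\mathbb A^1$ that degenerates $G/P_\la$ to the projectively normal toric variety of $\Delta_\la$. We record two further consequences.

\begin{cor}\label{cor:SW}
For every $G/P\subset\PP(V_\la)$, the Chevalley polytope of the reduced expression \eqref{eq:word} is a Newton--Okounkov body. The vectors $f_{k_\ell}^{x_{k_\ell}}\cdots f_{k_1}^{x_{k_1}}v_\la$ with $x\in\Si_\la$ form a basis of $V_\la$. Both its dual basis and the basis $\{p_x\}$ are Khovanskii bases of the homogeneous coordinate ring.
\end{cor}
\begin{proof}
The first assertion is contained in Theorem~\ref{thm:main}\,\textbf{(ii)}. The value of $p\in V_\la^*$ on the vector indexed by $x$ is a nonzero constant times the coefficient of $t^x$ in the polynomial of Definition~\ref{df:valuation}. By Lemma~\ref{lem:leading}, these vectors pair triangularly with the $p_x$, so they form a basis. The dual basis element indexed by $x$ has zero coefficient at $t^{x'}$ for all other $x'\in\Si_\la$, so its value under $\nu$ is $x$ by \eqref{eq:values}. The values in degree one generate the value semigroup by Theorem~\ref{thm:main}\,\textbf{(i)}.
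\end{proof}

\begin{rem}
Corollary~\ref{cor:SW} proves the existence conjecture of \cite{SW}. That paper also conjectures the Khovanskii property for \emph{every} basis made of monomials in the $f_i$, and a Minkowski decomposition for \emph{every} reduced expression. We obtain these statements only for the bases and expressions above.
\end{rem}

\begin{cor}
If $\la$ is the weight of the anticanonical bundle of $G/P$, then $\Delta_\la$ is a translate of a reflexive polytope. Hence $G/P$ degenerates, in its anticanonical embedding, to a Gorenstein toric Fano variety.
\end{cor}
\begin{proof}
We argue as in \cite{Ste1}. The Ehrhart polynomial of $\Delta_\la$ is $L(m)=\dim V_{m\la}$, of degree $\ell=\dim G/P$. So $\Delta_\la$ has full dimension in the space of the coordinates $k_1,\ldots,k_\ell$. Serre duality gives $L(-m)=(-1)^\ell L(m-1)$. For a lattice polytope this identity characterizes reflexivity up to translation \cite{Hib}.
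\end{proof}

\section{Proof of the degeneration theorem}\label{sec:proof}
We state four lemmas in the course of the argument and prove them in section~\ref{sec:lemmas}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The signs of the functions $\ga_k$ tell us when a framed module can be enlarged or shrunk.

\begin{lem}\label{lem:moves}
Let $x\in D_\la$ and $k\ge1$.
\begin{itemize}
\item[\textbf{(a)}] If $\ga_k(\la,x)>0$, then $x+e_k\in D_\la$.
\item[\textbf{(b)}] If $\ga_{k+n}(\la,x)<0$, then $x-e_k\in D_\la$.
\item[\textbf{(c)}] If $k\le n$, then $\ga_k(\la,x)\ge0$.
\item[\textbf{(d)}] If $x\neq0$, there is an $l\ge1$ with $\ga_l(\la,x)\ge0>\ga_{l+n}(\la,x)$.
\end{itemize}
\end{lem}

These moves include the crystal operators, which leads to the following identification.

\begin{lem}\label{lem:equal}
We have $D_\la=\Si_\la$.
\end{lem}

\begin{lem}\label{lem:additive}
We have $D_\la+D_\mu=D_{\la+\mu}$.
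\end{lem}

Together these two lemmas give \textbf{(i)}. For the remaining parts we need saturation.

\begin{lem}\label{lem:saturated}
Let $x\in\Z^\infty$ and let $q$ be a positive integer. If $qx\in\Si_{q\la}$, then $x\in\Si_\la$.
\end{lem}

A lattice point $x$ of $\Delta_\la$ is a rational convex combination of elements of $\Si_\la$. So $qx$ is a sum of $q$ such elements for some $q\ge1$. By \textbf{(i)} it lies in $\Si_{q\la}$, and Lemma~\ref{lem:saturated} gives $x\in\Si_\la$. Taking convex hulls in \textbf{(i)} gives $\Delta_{\la+\mu}=\Delta_\la+\Delta_\mu$. In particular, the lattice points of $m\Delta_\la=\Delta_{m\la}$ form the set $\Si_{m\la}$, which is the $m$-fold sum of $\Si_\la$. By \eqref{eq:values}, the Newton--Okounkov body is the closed convex hull of the sets $\frac1m\Si_{m\la}$, which is $\Delta_\la$. This proves \textbf{(ii)}.

By \textbf{(i)}, the set $\Si$ is a semigroup generated by the elements that correspond to the variables of $S$. It is normal by Lemma~\ref{lem:saturated}. The family is now given by the usual construction for SAGBI bases \cite{CHV}, which we spell out.

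Choose $N$ such that all $\Si_{\la^j}$, and hence all $\Si_{\la(m)}$, are supported in $\{1,\ldots,N\}$. Write $p(t)=p(y_N(t_N)\cdots y_1(t_1))$. By Lemma~\ref{lem:leading}, the map $p\mapsto p(t)$ is injective on each $V_{\la(m)}^*$. So $R$ is the subalgebra of $\C[t_1,\ldots,t_N,z_1,\ldots,z_r]$ generated by the $z_jp_x(t)$ with $x\in\Si_{\la^j}$. Choose integers $\vartheta_1\gg\cdots\gg\vartheta_N>0$ such that $t^x$ is the unique monomial of largest $\vartheta$-weight in each of these finitely many $p_x(t)$. Then
\[
\tilde p_x=\tau^{\vartheta\cdot x}\,p_x(\tau^{-\vartheta_1}t_1,\ldots,\tau^{-\vartheta_N}t_N)
\]
is a polynomial in $t$ and $\tau$ that is congruent to $t^x$ modulo $\tau$. Let $\cR$ be the $\C[\tau]$-algebra generated by the $z_j\tilde p_x$.

Rescaling the $t_k$ gives $\cR[\tau^{-1}]\cong R[\tau^{\pm1}]$, and this rescaling is trivial at $\tau=1$. Each graded piece $\cR_m$ is finitely generated and torsion-free over $\C[\tau]$, hence free of rank $\dim V_{\la(m)}$. Setting $\tau=0$ gives a ring homomorphism $\cR/\tau\cR\to\C[\Si]$, which is surjective by \textbf{(i)}. In degree $m$ both sides have dimension $\dim V_{\la(m)}=\#\Si_{\la(m)}$, so it is an isomorphism. This proves \textbf{(iii)}.
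\end{proof}

\section{Proofs of the four lemmas}\label{sec:lemmas}

\begin{proof}[Proof of Lemma~\ref{lem:moves}]
Let $A$ be a $\la$-framed module with dimension vector $x$.

\textbf{(a)} By \eqref{eq:euler},
\[
\dim\ker\psi_k\ge\dim E_k(A)-x_{k-n}=\ga_k(\la,x)+x_k>x_k.
\]
Identify $A_k$ with its image under $\varphi_k$. Choose a subspace $\tilde A_k$ of dimension $x_k+1$ with $A_k\subset\tilde A_k\subset\ker\psi_k$. Replace $A_k$ by $\tilde A_k$ and $\varphi_k$ by the inclusion of $\tilde A_k$ into $E_k(A)$. For $k<l<k+n$, compose $\varphi_{lk}$ with the inclusion $M_{lk}\otimes A_k\subset M_{lk}\otimes\tilde A_k$. All the maps $\varphi_l$ remain injective.

We check the relations $\psi_l\varphi_l=0$. Only those with $k\le l\le k+n$ are affected. For $l=k$, the map $\psi_k$ is unchanged and vanishes on $\tilde A_k$. For $k<l<k+n$, the new $\varphi_l$ takes values in the old $E_l(A)$. On this subspace the new $\psi_l$ agrees with the old one by naturality, because the new $\varphi_k$ extends the old one. For $l=k+n$, the map $\varphi_l$ is unchanged and $\psi_l$ is composed with the inclusion $A_k\subset\tilde A_k$. So we have a $\la$-framed module with dimension vector $x+e_k$.

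\textbf{(b)} The map $\psi_{k+n}$ vanishes on the image of the injective map $\varphi_{k+n}$. Hence
\[
\operatorname{rank}\psi_{k+n}\le\dim E_{k+n}(A)-x_{k+n}=\ga_{k+n}(\la,x)+x_k<x_k.
\]
Choose a hyperplane $H\subset A_k$ containing the image of $\psi_{k+n}$. For $k<l<k+n$, the map $\widehat\varphi_{lk}$ takes values in $H$, so $\varphi_{lk}$ takes values in $M_{lk}\otimes H$ by naturality. By Remark~\ref{rem:sub}, replacing $A_k$ by $H$ gives a $\la$-framed module with dimension vector $x-e_k$.

\textbf{(c)} This follows from \eqref{eq:euler}, since $A_{k-n}=0$ and $\varphi_k$ is injective.

\textbf{(d)} If $K$ is the last index with $x_K\ne0$, then $\ga_{K+n}(\la,x)=-x_K<0$. Let $l\ge1$ be minimal with $\ga_{l+n}(\la,x)<0$. Then $\ga_l(\la,x)\ge0$, by \textbf{(c)} if $l\le n$ and by minimality otherwise.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:equal}]
Clearly $0\in D_\la$. If $x\in D_\la$ and $\tilde f_ix=x+e_k$, then $\sigma_k>\sigma_{k-n}$. By \eqref{eq:difference} and Lemma~\ref{lem:moves}\,\textbf{(a)}, we have $\tilde f_ix\in D_\la$. Hence $\Si_\la\subset D_\la$.

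For the converse we use induction on $|x|$. Let $0\ne x\in D_\la$, let $K$ be the last index with $x_K\neq0$, and put $i=i_K$. The sequence \eqref{eq:sequence} is eventually zero and contains $\sigma_K=x_K>0$. So there is a \emph{last} index $k$ at which it attains its maximum. We have $k\ge1$, because $\sigma_i\ge\sigma_{i-n}$ by Lemma~\ref{lem:moves}\,\textbf{(c)}. Since $\sigma_{k+n}<\sigma_k$, Lemma~\ref{lem:moves}\,\textbf{(b)} gives $x-e_k\in D_\la$. By induction, $x-e_k\in\Si_\la$.

Passing from $x$ to $x-e_k$ lowers the terms of \eqref{eq:sequence} before $\sigma_k$ by two, lowers $\sigma_k$ by one, and fixes the later terms. So $k$ is the \emph{first} index at which the new sequence attains its maximum. Therefore $x=\tilde f_i(x-e_k)\in\Si_\la$.
\end{proof}

From now on we apply Lemma~\ref{lem:moves} directly to $\Si_\la$.

\begin{proof}[Proof of Lemma~\ref{lem:additive}]
The direct sum of a $\la$-framed module and a $\mu$-framed module is $(\la+\mu)$-framed. This gives one inclusion, and Lemma~\ref{lem:cut} gives the other.
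\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:saturated}]
We have $x\ge0$, and we use induction on $|x|$. Suppose $x\neq0$. Lemma~\ref{lem:moves}\,\textbf{(d)} for $qx\in\Si_{q\la}$ and the linearity of \eqref{eq:gamma} give a $k$ with
\[
\ga_k(\la,x)\ge0\qquad\text{and}\qquad\ga_{k+n}(\la,x)\le-1.
\]
For $0\le j<q$ we have $\ga_{k+n}(q\la,qx-je_k)\le-q+j<0$. Applying Lemma~\ref{lem:moves}\,\textbf{(b)} $q$ times gives $q(x-e_k)\in\Si_{q\la}$. By induction, $x-e_k\in\Si_\la$. Since $\ga_k(\la,x-e_k)>0$, Lemma~\ref{lem:moves}\,\textbf{(a)} gives $x\in\Si_\la$.
\end{proof}

\section{Equations of the limit in terms of standard tuples}\label{sec:groebner}
We now single out one decomposition of each point of $\Si_{\la+\mu}$. In this section $u$ denotes a point of $\Si_\la$ and $v$ a point of $\Si_\mu$, and we abbreviate $\ga_k(u)=\ga_k(\la,u)$ and $\ga_k(v)=\ga_k(\mu,v)$.

\begin{df}
Put
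\[
h(u,v)=\sum_{k\ge1}d_k\,v_k\,\ga_k(\la,u).
\]
Given dominant weights $\mu^1,\ldots,\mu^m$, a tuple $(x^1,\ldots,x^m)\in\Si_{\mu^1}\times\cdots\times\Si_{\mu^m}$ is \emph{standard} if $h(x^a,x^b)=0$ for all $a<b$.
\end{df}

The expression $h(u,v)$ is bilinear in $(\la,u)$ and $v$. In simply-laced types it is the expression that occurs in Nakajima's dimension formulas for graded quiver varieties. From \eqref{eq:gamma} and the identity $d_ka_{kl}=d_la_{lk}$ we get
\begin{equation}\label{eq:increments}
\begin{aligned}
h(u,v\pm e_k)&=h(u,v)\pm d_k\ga_k(u),\\
h(u\pm e_k,v)&=h(u,v)\pm d_k\ga_{k+n}(v),\\
h(u+e_k,v+e_k)&=h(u+e_k,v)+h(u,v+e_k)-h(u,v)-d_k.
\end{aligned}
\end{equation}

\begin{lem}\label{lem:nonnegative}
We have $h(u,v)\ge0$ for all $u\in\Si_\la$ and $v\in\Si_\mu$.
\end{lem}
\begin{proof}
Take a counterexample with $|u|+|v|$ minimal. Then $v\ne0$, so Lemma~\ref{lem:moves}\,\textbf{(d)} gives a $k$ with $\ga_k(v)\ge0>\ga_{k+n}(v)$. By part \textbf{(b)} of that lemma, $v-e_k\in\Si_\mu$. Minimality gives
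\[
0\le h(u,v-e_k)=h(u,v)-d_k\ga_k(u),
\]
so $\ga_k(u)<0$. Parts \textbf{(c)} and \textbf{(b)} now give $k>n$ and $u-e_{k-n}\in\Si_\la$. But then
\[
h(u-e_{k-n},v)=h(u,v)-d_k\ga_k(v)<0,
\]
which contradicts minimality.
\end{proof}

\begin{lem}\label{lem:straighten}
If $h(u,v)>0$, there are $u'\in\Si_\la$ and $v'\in\Si_\mu$ with $u'+v'=u+v$ and $|u'|>|u|$.
\end{lem}
\begin{proof}
Choose a $\la$-framed module $A$ with dimension vector $u$ and a $\mu$-framed module $B$ with dimension vector $v$. Denote their framing spaces by $W^A_k$ and $W^B_k$. For a family $\theta$ of $\F_k$-linear maps $\theta_k:B_k\to E_k(A)$, consider the spaces $C_k=A_k\oplus B_k$ with framing $W_k^A\oplus W_k^B$ and the injective maps
\[
\varphi_k^C=\begin{pmatrix}\varphi_k^A&\theta_k\\0&\varphi_k^B\end{pmatrix}:A_k\oplus B_k\longrightarrow E_k(A)\oplus E_k(B).
\]
The map $\psi_k^C$ is also block triangular. Its diagonal blocks are $\psi_k^A$ and $\psi_k^B$, and its upper right block is $\F$-linear in $\theta$. So the only block of $\psi^C_k\varphi^C_k$ that can be nonzero lies in $\Hom_{\F_k}(B_k,A_{k-n})$ and is $\F$-linear in $\theta$. The $\theta$ for which $C$ is a $(\la+\mu)$-framed module therefore form an $\F$-space $Z$ with
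\begin{equation}\label{eq:cocycles}
\dim_\F Z\ge\sum_kd_kv_k\bigl(\dim_{\F_k}E_k(A)-u_{k-n}\bigr)=h(u,v)+\sum_kd_kv_ku_k.
\end{equation}

For $\theta\in Z$, apply Lemma~\ref{lem:cut} to $C$ and the subspaces $W_k^B$. We obtain a $\mu$-framed submodule $C'$ with a $\la$-framed quotient. Let $v'$ and $u'$ be their dimension vectors. We claim that $C'_k\cap A_k=0$ for all $k$. If this holds for all smaller indices, then $E_k(C')\cap E_k(A)=0$, and the claim follows from the injectivity of $\varphi_k^C$. Hence $v'\le v$.

Suppose that $v'=v$. Then each $C'_k$ is the graph of an $\F_k$-linear map $\eta_k:B_k\to A_k$. Likewise $E_k(C')$ is the graph of the map $\bar\eta_k:E_k(B)\to E_k(A)$ that is zero on $W_k^B$ and equals $1\otimes\eta_l$ on the other summands. The inclusion $\varphi_k^C(C'_k)\subset E_k(C')$ says that
\[
\theta_k=\bar\eta_k\varphi_k^B-\varphi_k^A\eta_k.
\]
The families $\theta$ of this form make up an $\F$-space of dimension at most $\sum_kd_kv_ku_k$. By \eqref{eq:cocycles}, some $\theta\in Z$ is not of this form. For that $\theta$ we have $|v'|<|v|$, and so $|u'|>|u|$.
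\end{proof}

\begin{prop}\label{prop:standard}
Each $x\in\Si_{\mu^1+\cdots+\mu^m}$ is the sum of exactly one standard tuple in $\Si_{\mu^1}\times\cdots\times\Si_{\mu^m}$.
\end{prop}
\begin{proof}
Tuples with sum $x$ exist by Theorem~\ref{thm:main}\,\textbf{(i)}. One that maximizes $\sum_a(m-a)|x^a|$ is standard by Lemmas~\ref{lem:nonnegative} and \ref{lem:straighten}.

If $(x^1,\ldots,x^m)$ is standard, then so is the pair $(x^1,x^2+\cdots+x^m)$, by bilinearity. It therefore suffices to prove uniqueness for pairs. We use induction on $|x|$, the case $x=0$ being clear. For $0\ne x\in\Si_{\la+\mu}$, choose $k$ with
\[
\ga_k(\la+\mu,x)\ge0>\ga_{k+n}(\la+\mu,x).
\]
Let $(u,v)$ be a standard pair with sum $x$. We show that subtracting $e_k$ from one of its entries gives a standard pair. We use Lemma~\ref{lem:moves}, Lemma~\ref{lem:nonnegative} and \eqref{eq:increments} throughout.

Suppose first that $\ga_{k+n}(v)<0$. Then $v-e_k\in\Si_\mu$, so $0\le h(u,v-e_k)=-d_k\ga_k(u)$. If $\ga_k(u)<0$, then $\ga_k(v)>0$, so $v+e_k\in\Si_\mu$ and $h(u,v+e_k)=d_k\ga_k(u)<0$. This is impossible. Hence $\ga_k(u)=0$, and $(u,v-e_k)$ is standard.

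Suppose next that $\ga_{k+n}(v)\ge0$. Then $\ga_{k+n}(u)<0$, so $u-e_k\in\Si_\la$ and
\[
0\le h(u-e_k,v)=-d_k\ga_{k+n}(v)\le0.
\]
Hence $(u-e_k,v)$ is standard.

By induction there is only one standard pair $(u^0,v^0)$ with sum $x-e_k$. Two different standard pairs with sum $x$ would therefore have to be $(u^0+e_k,v^0)$ and $(u^0,v^0+e_k)$. The last line of \eqref{eq:increments} would then give $h(u^0+e_k,v^0+e_k)=-d_k$, contradicting Lemma~\ref{lem:nonnegative}.
\end{proof}

We return to the rings of section~\ref{sec:statement}.

\begin{thm}\label{thm:groebner}
For all dominant weights $\la^1,\ldots,\la^r$, the kernel of $S\to\C[\Si]$ has a Gr\"obner basis consisting of quadratic binomials. In particular, $\C[\Si]$ is a Koszul algebra.
\end{thm}
\begin{proof}
Choose an integer $T$ larger than $2|x|$ for every variable $X_{j,x}$. Give $X_{j,x}$ the positive weight $1+jT|x|-|x|^2$, and fix a monomial order refining this weight.

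Let $u\in\Si_{\la^j}$ and $v\in\Si_{\la^{j'}}$, where either $j<j'$, or $j=j'$ and $|u|\ge|v|$. If $h(u,v)>0$, then Lemma~\ref{lem:straighten} gives a binomial
\begin{equation}\label{eq:binomial}
X_{j,u}X_{j',v}-X_{j,u'}X_{j',v'}
\end{equation}
in the kernel, with $s=|u'|-|u|>0$. The weight of its first term exceeds that of its second term by
\[
s\bigl((j'-j)T+2|u|-2|v|+2s\bigr)>0.
\]
So the first term is the leading one.

Consider a monomial that is divisible by none of these leading terms. List its factors $X_{j,x}$ by increasing $j$, and for equal $j$ by weakly decreasing $|x|$. The points $x$ then form a standard tuple. The list of weights of this tuple and its sum are determined by the image of the monomial in $\C[\Si]$. By Proposition~\ref{prop:standard}, different monomials of this kind have different images, so they are linearly independent in $\C[\Si]$. Hence the binomials \eqref{eq:binomial} form a Gr\"obner basis. An algebra defined by a quadratic Gr\"obner basis is Koszul.
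\end{proof}

\begin{cor}
The products $p_{x^1}\cdots p_{x^m}$, taken over the standard tuples in $\Si_{\mu^1}\times\cdots\times\Si_{\mu^m}$, form a basis of $V_{\mu^1+\cdots+\mu^m}^*$.
\end{cor}
\begin{proof}
By Lemma~\ref{lem:leading} and Proposition~\ref{prop:standard}, their leading monomials are the $t^x$ with $x\in\Si_{\mu^1+\cdots+\mu^m}$, each occurring once.
\end{proof}

\section{Examples in exceptional types}\label{sec:examples}
By Lemmas~\ref{lem:moves} and \ref{lem:equal}, one can list $\Si_\la$ by starting from $0$ and adding $e_k$ whenever $\ga_k>0$.

\subsection{Type $G_2$}
Let $\al_1$ be short, so that $|a_{12}|=3$, $|a_{21}|=1$ and $(d_1,d_2)=(1,3)$. Only six coordinates occur, and
\[
\begin{aligned}
\ga_1&=\la_1-x_1,&\ga_3&=3x_2-x_1-x_3,&\ga_5&=3x_4-x_3-x_5,\\
\ga_2&=\la_2+x_1-x_2,&\ga_4&=x_3-x_2-x_4,&\ga_6&=x_5-x_4-x_6.
\end{aligned}
\]
The set $\Si_{\om_1}$ was listed in the introduction, with $x_6=0$ omitted. For $u=111000$ we have $h(u,u)=1$, and the standard pair with sum $2u$ is $(112000,110000)$. This gives the quadric found there. The set $\Si_{\om_2}$ consists of the fourteen vectors
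\[
\begin{gathered}
000000,\ 010000,\ 011000,\ 012000,\ 013000,\ 012100,\ 013100,\\
013200,\ 012110,\ 013110,\ 013210,\ 013220,\ 013230,\ 013231.
\end{gathered}
\]
The integrality of the polytopes in this type was already obtained in \cite{Fuj}.

\subsection{Type $F_4$}
Use Bourbaki's numbering and take $\la=\om_2$, so that $\dim V_\la=1274$. Written in blocks of four, the recursion \eqref{eq:greedy} gives
\[
c(\om_2)=(0,1,2,2\mid1,2,4,2\mid1,3,4,2\mid2,3,4,2\mid1,2,2,0\mid1,1,0,0).
\]
Its twenty nonzero entries give the reduced expression
\[
w^{P}=(s_2s_1)(s_3s_2s_1)(s_4s_3s_2s_1)^3(s_4s_3s_2).
\]
The polytope $\Delta_{\om_2}$ is a $20$-dimensional lattice polytope in the box $0\le x\le c(\om_2)$, with $1274$ lattice points. By Theorems~\ref{thm:main} and \ref{thm:groebner}, the variety $F_4/P_2$ degenerates inside $\PP^{1273}$ to the toric variety of this polytope, which is projectively normal and cut out by quadratic binomials.

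\end{document}
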